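\documentclass[11pt,reqno]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\T}{\mathbf T}
\newcommand{\X}{\mathbf X}\newcommand{\PP}{\mathbf P}\newcommand{\E}{\mathbf E}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\sR}{\mathscr R}\newcommand{\sD}{\mathscr D}
\newcommand{\sK}{\mathscr K}\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
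\newcommand{\eps}{\varepsilon}\newcommand{\TV}{\mathrm{TV}}

\begin{document}
\title{Unique ergodicity of quasilinear rough evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider dissipative quasilinear parabolic equations $du=F_0(u)\,dt+F(u)\cdot d\X$ driven by finitely many fractional Brownian motions. We prove that there is a unique stationary solution, and that every solution converges to it in law, if H\"ormander's bracket condition holds and one state is approximately reachable. The noise may be multiplicative with Hurst index $H>1/4$, or additive with any $H\in(0,1)$. Only the logarithm of the Lipschitz constant of the flow has to be integrable. We deduce unique ergodicity for the one-dimensional stochastic Landau--Lifshitz--Gilbert equation with as few as two driving processes, and we extend the unique ergodicity theorem of Hairer and Mattingly for the two-dimensional Navier--Stokes equations to every Hurst index.
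\end{abstract}

{\small\textit{Mathematics Subject Classification ---} 60L50, 60H15, 37L40, 37H05, 60G22}

\tableofcontents

\section{Introduction}

We study the long-time behaviour of quasilinear parabolic equations of the form
\begin{equation}\label{problem}
du_t=F_0(u_t)\,dt+\sum_{i=1}^dF_i(u_t)\,d\X^i_t,\qquad u_0=x,
\end{equation}
where $F_0$ is a nonlinear operator of second order, the $F_i$ are Nemytskii operators, and $\X$ is the rough path lift of a fractional Brownian motion with Hurst index $H$. Hocquet and Neam\c tu \cite{HN22} solved such equations locally in time and showed that global solutions generate a random dynamical system. They applied this to the Landau--Lifshitz--Gilbert (LLG) equation, and proposed its equilibria and the transitions between them as a subject for further work. Pathwise methods have since produced flows and invariant manifolds for other equations, see for instance \cite{EW26,GV26}. Here we ask whether the solution of \eqref{problem} forgets its initial datum, although the noise acts in only finitely many directions.

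We show that it does if the equation is dissipative, satisfies H\"ormander's condition, and can be steered close to one fixed state (Theorem~\ref{thm:hormander}). In that case there is exactly one stationary solution, all solutions converge to it in law, and their time averages converge almost surely. This follows from an abstract result on random dynamical systems, Theorem~\ref{thm:main}.

For semilinear equations with polynomial nonlinearity and additive white noise, unique ergodicity under a bracket condition is due to Hairer and Mattingly \cite{HM06,HM11}. Their proof uses the Markov property, Malliavin integration by parts, and moment bounds on the Jacobian of the flow. For \eqref{problem} the Markov property fails when $H\ne1/2$. Moreover, pathwise estimates bound the Jacobian only by the exponential of a high power of the norms of $u$ and $\X$, which is not integrable. Gerasimovi\v cs and Hairer \cite{GH19} proved non-degeneracy of the Malliavin matrix for semilinear equations with multiplicative Brownian noise. The ergodic theory for fractional noise in \cite{Ha05,HO07,HP13} treats finite-dimensional equations, where solutions can be made to coalesce or a strong Feller property holds. Closest to our method is the work of Kuksin, Nersesyan and Shirikyan \cite{KNS20}. They obtain exponential mixing from approximate controllability of the linearised equation, for bounded noise that is independent over successive time intervals. Kuksin and Shirikyan \cite{KS25} extend this to bounded stationary noise with rapidly fading memory. Fractional noise is unbounded, and its memory decays only polynomially.

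From \cite{HM06,KNS20} we take the idea of cancelling most of the Jacobian by a small variation of the noise. The resulting construction is an asymptotic coupling, as in \cite{GMR17,KuS18}. Three observations allow us to dispense with moments and with the Markov property.
\begin{enumerate}[label=(\arabic*)]
\item The variation is used only on a compact set of states and drivers. The expansion outside this set is controlled by the maximal ergodic inequality, for which a logarithmic moment suffices.
\item The transformation of the noise is an infinite composition of finite-dimensional maps. Its cost in total variation can be estimated factor by factor, without conditioning on the past. The memory of the noise therefore never enters.
\item A fixed random variable is almost insensitive to a bounded shift of the noise in the distant future. Applied to weak limits of observables, this turns the local coupling into convergence from every initial datum, with no recoupling after a failed attempt.
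\end{enumerate}

Our first application is the equation
\begin{equation}\label{LLG}
du=\big(u_{xx}+|u_x|^2u+\beta\,u\times u_{xx}+u\times g(u)\big)dt+\sum_{i=1}^d\phi_i\times u\,d\X^i,\qquad |u|=1,
\end{equation}
on an interval with Neumann conditions. A pathwise theory for the one-dimensional equation was developed in \cite{GuH23}, and transitions between equilibria under small Brownian noise were studied in \cite{BGJ17}. For $H=1/2$, Gussetti \cite{Gu22} proved that invariant measures exist, and obtained uniqueness for spatially constant noise. We prove uniqueness, convergence and full support for spatially varying noise of any intensity and every $H>1/4$ (Theorem~\ref{thm:LLG}). In particular, every solution spends a positive fraction of its time near each equilibrium. To our knowledge this is new also for Brownian noise. Our second application is the two-dimensional Navier--Stokes system with four forced modes, for every viscosity and every $H\in(0,1)$ (Theorem~\ref{thm:NS}). The case $H=1/2$ is that of \cite{HM06}.

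The method gives no rate of convergence. We also do not treat the LLG equation with periodic boundary conditions or with the quadratic noise of \cite{HN22}, for which we lack a dissipative estimate.

\paragraph{Structure of the paper.}
Section~\ref{s:prelim} describes the noise and states the abstract theorem. The coupling is built in Section~\ref{s:operations}, and the theorem is proved in Section~\ref{s:proof}. Section~\ref{s:systems} treats quasilinear systems under H\"ormander's condition, and Section~\ref{s:examples} contains the two applications. The deterministic estimates for the LLG equation are in Appendix~\ref{app}.

\section{Preliminaries}\label{s:prelim}

\subsection{Frequently used notation}
We write $X_{s,t}=X_t-X_s$ and $\|\nu-\nu'\|_\TV=\sup_D|\nu(D)-\nu'(D)|$. A measurable map $\Phi$ of a probability space $(\Omega,\PP)$ into itself is \emph{nonsingular} if $\Phi_*\PP\ll\PP$. Constants $C,c$ may change from line to line. We denote by $\sD$ the space of paths $h\colon[0,1]\to\R^d$ with $h_0=0$ and $\dot h\in C_c^\infty(0,1)$. Finite-dimensional subspaces of $\sD$ carry an arbitrary norm $|\cdot|$.

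\subsection{The driving noise}
Let $B$ be a two-sided $d$-dimensional fractional Brownian motion with Hurst index $H$. Fix $\gamma\in(H/2,H\wedge\frac12)$ with $1/\gamma$ not an integer. We use one of two Polish spaces $(\sR,\varrho)$ of drivers on $[0,1]$.
\begin{enumerate}[label=(\alph*)]
\item If $H>1/4$, then $\sR$ is the space of geometric $\gamma$-H\"older rough paths with the inhomogeneous metric, and $T_h$ is translation by $h\in\sD$.
\item For additive noise and any $H$, we may instead take for $\sR$ the continuous paths starting at $0$, with the uniform metric and $T_hX=X+h$.
\end{enumerate}
In both cases $T$ is a group action. For each finite-dimensional $E\subset\sD$ it is continuous on $E\times\sR$, and
\begin{equation}\label{translation}
\varrho(T_h\X,\X)\le C|h|\qquad\text{for $h\in E$, $|h|\le1$, and $\X$ in a bounded set.}
\end{equation}
In case (a), $B$ has a canonical lift with stationary increments, whose norm has moments of all orders. The lift is a measurable function of the path, and on a set of full measure it commutes with all translations by $\sD$. See \cite[Chapters 9 and 15]{FV10} for these facts.

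Let $\X_n\in\sR$ be the driver obtained from $B$ on $[n,n+1]$, and let $\PP$ be the law of $\omega=(\X_n)_{n\in\Z}$ on $\Omega=\sR^{\Z}$. The shift $\theta$ preserves $\PP$ and is ergodic. Put $\cF_n=\sigma(\X_j:j<n)$, and let $T^n_h$ act as $T_h$ on the $n$-th coordinate of $\omega$.

\begin{lemma}\label{lem:noise}
\begin{enumerate}[label=(\roman*)]
\item Each finite-dimensional $E\subset\sD$ has a basis $e_1,\dots,e_m$ with the following property. For every $n$, $\PP$ is the law of $T^n_{\zeta\cdot e}\omega'$, where $\omega'$ is a random element of $\Omega$ and $\zeta$ is an independent standard Gaussian vector in $\R^m$.
\item There is a Borel set $\sR_*\subset\sR$ with $\PP(\X_0\in\sR_*)=1$ on which the path $X$ is $\gamma$-H\"older and has the following property at almost every $t\in(0,1)$: if $v\in\R^d$ and $v\cdot X_{t,t+s}=O(s^{2\gamma})$ as $s\downarrow0$, then $v=0$.
\end{enumerate}
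\end{lemma}

\begin{proof}
(i) The path with derivative $\dot h(\cdot-n)$ has squared Cameron--Martin norm $c_H\int|\widehat{\dot h}(\xi)|^2|\xi|^{2H-1}d\xi$. This is finite and independent of $n$. Take a basis that is orthonormal for this norm, regard its elements as such paths, and let $\zeta_i$ be the corresponding Paley--Wiener integrals. Then $B-\zeta\cdot e$ is independent of $\zeta$, and we let $\omega'$ be its lift.

(ii) This is the true roughness of \cite{FS13,HP13}, and we recall the argument. For fixed $t$, the matrix with columns $s^{-H}B_{t,t+js}$, $1\le j\le d$, is almost surely invertible and its law does not depend on $s$. Since $2\gamma>H$, its smallest singular value times $s^{H-2\gamma}$ tends to infinity in probability, hence almost surely along a sequence $s\downarrow0$. This gives the property at $t$, and Fubini's theorem concludes.
\end{proof}

By (i) and the Cauchy--Schwarz inequality, for each $h\in\sD$,
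\begin{equation}\label{CM}
\PP(T^n_h\omega\in D)\le C_h\,\PP(D)^{1/2}\qquad\text{for all $n$ and all Borel sets $D$.}
\end{equation}

\subsection{Notion of stationary state and main result}
Let $\cY$ be a closed subset of a separable Hilbert space $(\cX,|\cdot|)$. Let $S\colon\cY\times\sR\to\cY$ be a map, which in the applications is the solution at time one. Define $u_0(x,\omega)=x$ and $u_{n+1}(x,\omega)=S(u_n(x,\omega),\X_n)$.

\begin{assumption}\label{ass:main}
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} \emph{Smoothness.} $S$ extends continuously to $U\times\sR$, where $U\supset\cY$ is open. The derivatives $J=D_xS(x,\X)$ and $\cA h=\partial_sS(x,T_{sh}\X)|_{s=0}$, $h\in\sD$, exist and are norm continuous in $(x,\X)$. For $x\in\cY$ the operator $J$ is compact.
\item\label{A2} \emph{Dissipativity.} There are $q\in(0,1)$, a continuous $V\colon\cY\to[0,\infty)$ and a Borel $\Gamma\colon\sR\to[0,\infty)$ with $\E\Gamma(\X_0)<\infty$ such that, for $x,y\in\cY$ with $|y-x|\le1$,
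\[
V(S(x,\X))\le qV(x)+\Gamma(\X),\qquad |S(y,\X)-S(x,\X)|\le e^{V(x)+\Gamma(\X)}|y-x|.
\]
Moreover $S(\{V\le L\}\times\sK)$ is relatively compact for every $L$ and every compact $\sK\subset\sR$.
\item\label{A3} \emph{Non-degeneracy.} There is a Borel set $\sR_0$ with $\PP(\X_0\in\sR_0)=1$ such that, at every point of $\cY\times\sR_0$, the range of $J$ lies in the closure of $\cA\sD$.
\item\label{A4} \emph{Reachability.} There is $x_*\in\cY$ such that for all $L,\delta>0$ there is $N\ge1$ with the following property. Whenever $V(x)\le L$ and $\omega\in\Omega$, there are $h_0,\dots,h_{N-1}\in\sD$ with
$|u_N(x,T^0_{h_0}\cdots T^{N-1}_{h_{N-1}}\omega)-x_*|<\delta$.
\end{enumerate}
\end{assumption}

By \ref{A1}, the map $(x,h)\mapsto S(x,T_h\X)$ is $C^1$ on $U\times E$ for each finite-dimensional $E$, so $\cA$ is linear. No quantitative bound is assumed in \ref{A1}, \ref{A3} or \ref{A4}.

\begin{definition}
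A \emph{stationary state} is a probability measure $\Pi(dx,d\omega)=\mu_\omega(dx)\PP(d\omega)$ on $\cY\times\Omega$ that is invariant under $\Theta(x,\omega)=(S(x,\X_0),\theta\omega)$ and for which $\omega\mapsto\mu_\omega$ is $\cF_0$-measurable.
\end{definition}

The last condition says that the state does not anticipate the noise, as in \cite{Ha05}. An \emph{initial datum} will mean an $\cF_0$-measurable map $\xi\colon\Omega\to\cY$, for instance a constant.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:main} there is exactly one stationary state $\Pi$, and $x_*$ belongs to the support of its first marginal. For every initial datum $\xi$:
\begin{enumerate}[label=(\roman*)]
\item the law of $(u_n(\xi,\omega),\theta^n\omega)$ converges weakly to $\Pi$;
\item almost surely, $\frac1N\sum_{n<N}\delta_{(u_n(\xi,\omega),\theta^n\omega)}$ converges weakly to $\Pi$.
\end{enumerate}
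\end{theorem}

\subsection{A lemma on Gaussian measures}

\begin{lemma}\label{lem:gauss}
Let $\mathsf N$ be the standard Gaussian measure on $\R^m$, and let $\kappa\colon\R^m\to\R^m$ satisfy $\sup|\kappa|+\operatorname{Lip}\kappa\le\eps\le\frac12$. Then $I+\kappa$ is nonsingular and $\|(I+\kappa)_*\mathsf N-\mathsf N\|_\TV\le C_m\eps$.
\end{lemma}

\begin{proof}
The map $I+\kappa$ is a bi-Lipschitz homeomorphism, hence nonsingular. Let $p$ be the Gaussian density. By the change of variables formula, the distance is at most
$\int|p(\zeta+\kappa(\zeta))\det(I+D\kappa(\zeta))-p(\zeta)|\,d\zeta\le C_m\eps$.
\end{proof}

\section{Operations on the driving path}\label{s:operations}

Assumption~\ref{ass:main} is in force in this section and the next.

\subsection{A stabilising feedback}

\begin{lemma}\label{lem:feedback}
Let $K\subset\cY$ and $\sK\subset\sR_0$ be compact. There are $\delta>0$, a finite-dimensional $E\subset\sD$, and a bounded Lipschitz map $Q\colon\cY\times\sR\to\mathcal L(\cX,E)$ with bounded support, such that the following holds. If $x,y\in\cY$, $|y-x|\le\delta$ and $h=Q(x,\X)(y-x)$, then
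\[
|S(y,T_h\X)-S(x,\X)|\le|y-x|\cdot
\begin{cases}e^{-2}&\text{if }(x,\X)\in K\times\sK,\\ e^{1+V(x)+\Gamma(\X)}&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Put $\eps=e^{-2}/2$ and fix a point of $K\times\sK$. Since $J$ is compact, there is an orthogonal projection $P$ of finite rank with $\|J-JP\|<\eps/2$. By \ref{A3}, the images under $J$ of a basis of $P\cX$ can be approximated by elements of $\cA\sD$. This gives a bounded finite-rank operator $Q'\colon\cX\to\sD$ with $\|J+\cA Q'\|<\eps$. By \ref{A1} the inequality persists on a ball around the point. Cover $K\times\sK$ by finitely many such balls $O_j$, with operators $Q_j$, and let $E$ be spanned by their ranges.

The derivatives in \ref{A1} are continuous and $K\times\sK$ is compact. Hence there are a neighbourhood $O$ of $K\times\sK$ and $\delta\in(0,1)$ such that
\begin{equation}\label{linearisation}
|S(x+v,T_h\X)-S(x,\X)-Jv-\cA h|\le\eps|v|
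\end{equation}
whenever $(x,\X)\in O$, $|v|\le\delta$, $h\in E$ and $|h|\le|v|\max_j\|Q_j\|$.

Choose Lipschitz functions $\chi_j\ge0$, supported in $O_j\cap O$, whose sum $\chi$ is at most $1$ and equals $1$ on $K\times\sK$. Set $Q=\sum_j\chi_jQ_j$ and $v=y-x$. Where $\chi=0$ we have $h=0$, and \ref{A2} gives the claim. Elsewhere \eqref{linearisation} yields
\[
|S(y,T_h\X)-S(x,\X)|\le2\eps|v|+(1-\chi)|Jv|.
\]
This proves the first bound. The second follows because $|Jv|\le(e^{V(x)+\Gamma(\X)}+\eps)|v|$, by \ref{A2} and \eqref{linearisation} with $h=0$.
\end{proof}

\subsection{Coupling with the trajectory issued from $x_*$}

The random variable $r(\omega)=V(x_*)+\sum_{j\ge1}q^{j-1}\Gamma(\X_{-j})$ is integrable, and \ref{A2} gives
\begin{equation}\label{absorbing}
V(u_n(x,\omega))\le q^nV(x)-V(x_*)+r(\theta^n\omega),\qquad n\ge0.
\end{equation}

\begin{proposition}\label{prop:coupling}
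For each $\eps>0$ there are $\delta>0$ and an event $\Omega_\eps$ with $\PP(\Omega_\eps)\ge1-\eps$ such that, for every initial datum $\eta$, there is a Borel map $\Xi\colon\Omega\to\Omega$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $(\Xi\omega)_n=\X_n$ for $n<0$, and $\varrho((\Xi\omega)_n,\X_n)\to0$ as $n\to\infty$.
\item $\Xi$ is nonsingular and $\|\Xi_*\PP-\PP\|_\TV\le\eps$.
\item On $\Omega_\eps\cap\{|\eta-x_*|\le\delta\}$ we have $|u_n(\eta,\Xi\omega)-u_n(x_*,\omega)|\le\delta e^{-n}$ for all $n\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} For $L>0$ and a compact $\sK\subset\sR_0$, put
\[
\Omega'=\{\X_{-1},\X_0\in\sK,\ r\circ\theta^{-1}\le L\},\qquad g=(3+r+\Gamma(\X_0))\mathbf 1_{\Omega\setminus\Omega'}.
\]
Choose $L$ and $\sK$ so that $\E g\le\eps$. By the maximal ergodic inequality, the event
\[
\Omega_\eps=\Big\{\sum\nolimits_{n<N}g\circ\theta^n\le N\ \text{ for all }N\ge1\Big\},
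\]
where the sum starts at $n=0$, has probability at least $1-\eps$.

Let $K$ be the closure of $S(\{V\le L\}\times\sK)\cup\{x_*\}$, which is compact. Take $E$, $Q$ and $\delta$ from Lemma~\ref{lem:feedback}; we may decrease $\delta$ later. Set $x_n=u_n(x_*,\omega)$, $y_0=\eta$, and
\[
h_n=\mathbf 1_{\{|y_n-x_n|\le\delta e^{-n}\}}\,Q(x_n,\X_n)(y_n-x_n),\qquad y_{n+1}=S(y_n,T_{h_n}\X_n).
\]
Define $(\Xi\omega)_n=T_{h_n}\X_n$ for $n\ge0$, and leave the other coordinates unchanged. Then $y_n=u_n(\eta,\Xi\omega)$. We have $|h_n|\le C\delta e^{-n}$, and $h_n=0$ unless $\X_n$ lies in a fixed bounded set. So (i) follows from \eqref{translation}.

\emph{Step 2: contraction.} By \eqref{absorbing}, $V(x_n)\le r(\theta^n\omega)$. In particular $(x_n,\X_n)\in K\times\sK$ whenever $\theta^n\omega\in\Omega'$. Thus, as long as $|y_n-x_n|\le\delta e^{-n}$, Lemma~\ref{lem:feedback} gives
\[
|y_{n+1}-x_{n+1}|\le\exp\big(g(\theta^n\omega)-2\big)|y_n-x_n|.
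\]
Property (iii) follows by induction from the definition of $\Omega_\eps$.

\emph{Step 3: total variation.} Let $\sigma_n\omega=T^n_{h_n(\omega)}\omega$, and let $\Xi_N$ be the map that applies the shifts $h_0(\omega),\dots,h_{N-1}(\omega)$ only. These shifts are $\cF_N$-measurable, so they are not affected by $\sigma_N$. Therefore
\begin{equation}\label{composition}
\Xi_{N+1}=\Xi_N\circ\sigma_N,\qquad
\|(\Xi_{N+1})_*\PP-(\Xi_N)_*\PP\|_\TV\le\|(\sigma_N)_*\PP-\PP\|_\TV.
\end{equation}
Write $\omega=T^N_{\zeta\cdot e}\omega'$ as in Lemma~\ref{lem:noise}(i), and fix $\omega'$. The states $x_N$ and $y_N$ are $\cF_N$-measurable, so they do not depend on $\zeta$. Hence $\sigma_N$ acts by $\zeta\mapsto\zeta+\kappa(\zeta)$, where
\[
\kappa(\zeta)\cdot e=\mathbf 1_{\{|y_N-x_N|\le\delta e^{-N}\}}\,Q(x_N,T_{\zeta\cdot e}\X'_N)(y_N-x_N).
\]
We claim that $\sup|\kappa|+\operatorname{Lip}\kappa\le C\delta e^{-N}$, with $C$ depending only on $E$ and $Q$. Indeed, take two values of $\zeta$ that differ by an element of the unit ball of $E$. Either $\kappa$ vanishes at both, or one of the two drivers lies in a fixed bounded set and \eqref{translation} applies.

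For small $\delta$, Lemma~\ref{lem:gauss} now shows that $\sigma_N$ is nonsingular and that the right side of \eqref{composition} is at most $C\delta e^{-N}$. So the measures $(\Xi_N)_*\PP$ are absolutely continuous and converge in total variation. Their limit is $\Xi_*\PP$, because $(\Xi_N)_*\PP$ agrees with $\Xi_*\PP$ on $\cF_N$. Since $\Xi_0$ is the identity, $\|\Xi_*\PP-\PP\|_\TV\le C\delta$. Decreasing $\delta$ proves (ii).
\end{proof}

\section{Proof of the main result}\label{s:proof}

For each initial datum $\xi$, the variables $V(u_n(\xi,\omega))$ are bounded in probability by \eqref{absorbing}. By the last part of \ref{A2}, the laws of $u_n(\xi,\omega)$, $n\ge1$, are therefore tight.

\subsection{Loss of memory}
A \emph{test function} is a bounded Lipschitz function $f$ on $\cY\times\Omega$ that depends on finitely many coordinates of $\omega$. Countably many test functions determine weak convergence. Write $f_n^\xi(\omega)=f(u_n(\xi(\omega),\omega),\theta^n\omega)$.

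\begin{proposition}\label{prop:memory}
Let $\xi,\xi'$ be initial data and $f$ a test function. Let $Z,Z'$ be either
\begin{enumerate}[label=(\alph*)]
\item weak-$*$ limits in $L^\infty(\PP)$ of $f_n^\xi$ and $f_n^{\xi'}$ along a common subsequence, or
\item the upper limits of $\frac1N\sum_{n<N}f_n^\xi$ and $\frac1N\sum_{n<N}f_n^{\xi'}$.
\end{enumerate}
Then $Z=Z'$ almost surely.
\end{proposition}

\begin{proof}
We use the following property. If $\Phi,\Phi'$ are nonsingular and $f^\xi_n\circ\Phi-f^{\xi'}_n\circ\Phi'\to0$ on an event $D$, then
\begin{equation}\label{transfer}
Z\circ\Phi=Z'\circ\Phi'\quad\text{almost surely on }D.
\end{equation}
This is clear in case (b). In case (a), for every Borel $D'\subset D$ the measure $\Phi_*(\mathbf 1_{D'}\PP)$ has a density. Hence $\int_{D'}f_n^\xi\circ\Phi\,d\PP\to\int_{D'}Z\circ\Phi\,d\PP$ along the subsequence, and likewise for $\xi'$.

\emph{Step 1: steering.} Fix $\eps>0$ and take $\delta$ from Proposition~\ref{prop:coupling}. Choose a compact $K$ such that, for every $m\ge1$, each of $u_m(\xi,\omega)$ and $u_m(\xi',\omega)$ lies in $K$ with probability at least $1-\eps$. Take $N$ from \ref{A4} with $L=\max_KV$. Choose a compact $\sK\subset\sR^N$ that contains $(\X_0,\dots,\X_{N-1})$ with probability at least $1-\eps$. By continuity and compactness there are finitely many controls $k^1,\dots,k^l\in\sD^N$ such that each point of $K\times\sK$ is steered by one of them into the $\delta$-ball around $x_*$. None of these choices depends on $m$.

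Define $\Lambda_m\colon\Omega\to\Omega$ as follows. If $(u_m(\xi,\omega),\X_m,\dots,\X_{m+N-1})\in K\times\sK$, apply the first suitable $k^j$ to the coordinates $m,\dots,m+N-1$. Otherwise do nothing. At each point $\Lambda_m$ equals one of $l+1$ fixed translations. Applying \eqref{CM} $N$ times, we get
\begin{equation}\label{uniformac}
\PP(\Lambda_m\omega\in D)\le C\,\PP(D)^{2^{-N}},\qquad\text{with $C$ independent of $m$ and $D$.}
\end{equation}

\emph{Step 2: coupling.} The state $\eta=u_{m+N}(\xi,\Lambda_m\omega)$ is $\cF_{m+N}$-measurable, and $|\eta-x_*|<\delta$ with probability at least $1-2\eps$. Apply Proposition~\ref{prop:coupling} to $\eta$, with the origin of time moved to $m+N$. Call the resulting map $\Xi$, and put $\Phi_m=\Lambda_m\circ\Xi$. This map is nonsingular and fixes all coordinates before $m$. Since $\Xi$ fixes the coordinates before $m+N$, it does not change the choice of $k^j$.

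Construct $\Phi'_m$ from $\xi'$ in the same way. Outside an event of probability $5\eps$, both $u_n(\xi,\Phi_m\omega)$ and $u_n(\xi',\Phi'_m\omega)$ are asymptotic to the trajectory that starts from $x_*$ at time $m+N$ and is driven by $\omega$. Both modified drivers are asymptotic to $\omega$. So \eqref{transfer} gives
\begin{equation}\label{agree}
\PP(Z\circ\Phi_m\ne Z'\circ\Phi'_m)\le5\eps.
\end{equation}

\emph{Step 3: the limit $m\to\infty$.} Let $Z_m=\E[Z|\cF_m]$ and $D_m=\{|Z-Z_m|>\eps\}$. Then $\PP(D_m)\to0$ by martingale convergence, and $Z_m\circ\Phi_m=Z_m$. By Proposition~\ref{prop:coupling}(ii) and \eqref{uniformac},
\[
\PP(|Z\circ\Phi_m-Z|>2\eps)\le\PP(D_m)+\PP(\Phi_m\omega\in D_m)\le\PP(D_m)+C\,\PP(D_m)^{2^{-N}}+\eps.
\]
This is at most $2\eps$ for large $m$, and the same holds for $Z'$. With \eqref{agree} we obtain $\PP(|Z-Z'|>4\eps)\le9\eps$. As $\eps$ is arbitrary, $Z=Z'$.
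\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Existence.} The measures $\Pi_N=\frac1N\sum_{n=1}^N\Theta^n_*(\delta_{x_*}\otimes\PP)$ are tight and $\Theta$ is continuous. Hence a subsequence converges to a $\Theta$-invariant measure $\Pi$ with second marginal $\PP$. For bounded continuous $a$ and bounded Borel $b$,
\[
\int a(x)b(\omega)\,d\Pi_N=\int a(x)\,\E[b|\cF_0](\omega)\,d\Pi_N.
\]
All these measures have second marginal $\PP$. We may therefore approximate $b$ and $\E[b|\cF_0]$ in $L^1(\PP)$ by bounded continuous functions and pass to the limit. The identity then holds for $\Pi$, which means that $\mu_\omega$ is $\cF_0$-measurable.

\emph{Convergence and uniqueness.} Let $\Pi$ be any stationary state. Represent $\mu_\omega$ as the image of Lebesgue measure on $[0,1]$ under $\lambda\mapsto\xi_\lambda(\omega)$, where the $\xi_\lambda$ are initial data, jointly measurable in $(\lambda,\omega)$. Invariance gives $\int_0^1\E f_n^{\xi_\lambda}\,d\lambda=\Pi(f)$ for all $n$. By Proposition~\ref{prop:memory}(a) and weak-$*$ compactness, $\E f_n^\xi-\E f_n^{\xi_\lambda}\to0$ for each $\lambda$. Integrating in $\lambda$ gives $\E f_n^\xi\to\Pi(f)$. This proves (i), and also that $\Pi$ is unique.

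\emph{Time averages.} By Proposition~\ref{prop:memory}(b), the upper limit $Z$ of the averages of $f_n^\xi$ is almost surely the same for any two initial data. Comparing $x_*$ with $S(x_*,\X_{-1})$ shows that $Z=Z\circ\theta^{-1}$, so $Z$ is constant. Birkhoff's theorem for $\Pi$, with the data $\xi_\lambda$, identifies this constant as $\Pi(f)$. The same applies to $-f$, and (ii) follows.

\emph{Support.} Suppose that $\Pi(|x-x_*|<\delta)=0$. Choose $L$ with $\Pi(V\le L)>0$, and $N$ as in \ref{A4}. By \eqref{CM} and the $\cF_0$-measurability of $\mu_\omega$, translations of the coordinates $0,\dots,N-1$ are nonsingular for $\Pi$. So, for each fixed control, the open set of pairs $(x,\omega)$ that it steers into the $\delta$-ball is $\Pi$-null. Countably many such sets cover $\{V\le L\}\times\Omega$, a contradiction.\qed

\section{Quasilinear parabolic systems}\label{s:systems}

\subsection{Setting}
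Let $H^j$ be the Sobolev space of $\R^m$-valued functions on a torus $\T^n$, and let $H^\infty=\bigcap_jH^j$. A \emph{vector field} is a map $G\colon H^\infty\to H^\infty$ which, for some $r$ and all large $j$, extends to a $C^\infty$ map $H^{j+r}\to H^j$. We write $[F,G]=DG\,F-DF\,G$.

Consider \eqref{problem} in $\cX=H^k$, where $F_0$ is a vector field and $F_i(u)=f_i(\cdot,u(\cdot))$ for $i\ge1$. We assume that the $f_i$ are smooth, and that one of the following holds: they are affine in $u$, or they are bounded with all their derivatives and $k>n/2+2$. Let $\Psi_t$ be the flow of $dv=\sum_iF_i(v)\,d\X^i$. It acts pointwise, through a finite-dimensional rough flow that is smooth in the space variable and the initial value, and continuous in $(t,\X)$ together with all these derivatives \cite[Chapter 11]{FV10}. Put
\[
\Psi_t^*G(w)=D\Psi_t(w)^{-1}G(\Psi_t(w)),\qquad
\bE=L^2(0,1;H^{k+1})\cap H^1(0,1;H^{k-1}),\qquad\bF=L^2(0,1;H^{k-1}).
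\]
We include $\sup_t\|w_t\|_{H^k}$ in the norm of $\bE$, and use the same symbols on subintervals. A \emph{solution} of \eqref{problem} on $[0,1]$ is a path $u_t=\Psi_t(w_t)$ with $w\in\bE$ and
\begin{equation}\label{transformed}
\dot w=\Psi_t^*F_0(w),\qquad w_0=x.
\end{equation}
This is the usual flow transformation. For smooth drivers it gives the classical solution, and for $H=1/2$ the Stratonovich solution. Restarting $\Psi$ at an intermediate time does not change $u$. Replacing $\X$ by $T_h\X$ amounts to composing $\Psi_t$ on the right with the flow of $\sum_i\dot h^i\Psi_t^*F_i$; this holds for smooth $X$ and extends by continuity. Equivalently, one keeps $\Psi$ and solves
\begin{equation}\label{controlled}
\dot w=\Psi_t^*F_0(w)+\sum\nolimits_i\dot h^i_t\,\Psi_t^*F_i(w).
\end{equation}

Let $\cY\subset H^k$ be closed, and let $\pi$ be a $C^1$ retraction of a neighbourhood $U$ onto $\cY$. The tangent space $T_u\cY$ is the range of $D\pi(u)$.

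\begin{assumption}[Global parabolic well-posedness]\label{ass:P}
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The map $w\mapsto\Psi^*F_0(w)$ is $C^1$ from $\bE$ to $\bF$. It and its derivative are jointly continuous in $(w,\X)$.
\item\label{P2} For $w\in\bE$ put $L_t=D(\Psi_t^*F_0)(w_t)$. On each interval $[s,1]$, the Cauchy problem for $\dot z=L_tz+f$ has a unique solution, and $\|z\|_\bE\le C(\|z_s\|_{H^k}+\|f\|_\bF)$ with $C$ independent of $s$.
\item\label{P3} For all $x\in\cY$ and $\X\in\sR$, \eqref{transformed} has a unique solution in $\bE$. It satisfies $u_t\in\cY$, and $w\in C^1((0,1];H^j)$ for every $j$.
\end{enumerate}
\end{assumption}

For parabolic systems this assumption only excludes blow-up.

\begin{example}\label{exa:systems}
Let $F_0(u)=\sum_{j,l}a_{jl}(\cdot,u,Du)\partial_j\partial_lu+g(\cdot,u,Du)$ with smooth coefficients, and suppose that the eigenvalues of $\sum a_{jl}\xi_j\xi_l$ have positive real part for $\xi\ne0$. Let $k>n/2+2$ and $\cY=H^k$. Then Assumption~\ref{ass:P} holds as soon as all solutions exist up to time one.

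Indeed, $\Psi_t^*F_0$ has the same form, with leading coefficients conjugate to the $a_{jl}$. Since $H^{k-1}$ is an algebra, \ref{P1} holds. The leading coefficients of $L_t$ lie in $C([0,1];H^{k-1})$, so its leading part has maximal $L^2$-regularity in $H^{k-1}$; see \cite{PS16}. The other coefficients lie in $L^2(0,1;H^{k-1})$ and are absorbed by Gronwall's lemma. This gives \ref{P2}, and uniqueness follows in the same way. Smoothness for $t>0$ follows from Schauder estimates \cite[Chapter VII]{LSU68}.
\end{example}

\subsection{Ergodicity under H\"ormander's condition}
Let $\mathfrak L$ be the smallest linear space of vector fields that contains $F_1,\dots,F_d$ and is stable under $G\mapsto[F_i,G]$ for $0\le i\le d$. \emph{H\"ormander's condition} is
\begin{equation}\label{H}
T_u\cY\subset\overline{\{G(u):G\in\mathfrak L\}}^{\,H^k}\qquad\text{for every }u\in\cY\cap H^\infty.
\end{equation}

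A solution on $[0,\infty)$ is \emph{stationary} if the law of $(u_t,B_{t+\cdot}-B_t)$ does not depend on $t$, and $u_0$ is conditionally independent of $B$ given $B|_{(-\infty,0]}$. We call \eqref{problem} \emph{uniquely ergodic} if there is exactly one stationary solution in law, and its one-time marginal $\mu$ satisfies
\[
\E f(u_t)\to\int f\,d\mu,\qquad\frac1t\int_0^tf(u_s)\,ds\to\int f\,d\mu\quad\text{almost surely},\qquad t\to\infty,
\]
for every $u_0=x\in\cY$ and every bounded continuous $f\colon\cY\to\R$. For $H=1/2$ this implies that $\mu$ is the only invariant probability measure of the Markov semigroup.

\begin{theorem}\label{thm:hormander}
Suppose that Assumption~\ref{ass:P} and \eqref{H} hold, and that $S(x,\X)=u_1$ satisfies \ref{A2} and \ref{A4}. Then \eqref{problem} is uniquely ergodic, and $x_*\in\operatorname{supp}\mu$.
\end{theorem}

We verify \ref{A1} and \ref{A3} in two lemmas. Let $J_{t,s}$ be the propagator of $\dot z=L_tz$ on $H^k$.

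\begin{lemma}\label{lem:smooth}
Under Assumption~\ref{ass:P}, \ref{A1} holds and $(x,\X)\mapsto u\in C([0,1];\cY)$ is continuous. If $\sK$ is compact and $w$ stays bounded in $\bE$ as $(x,\X)$ ranges over a set $K\times\sK$, then $S(K\times\sK)$ is relatively compact.
\end{lemma}

\begin{proof}
Extend $S$ by $S(\pi(x),\X)$. The implicit function theorem, applied to \eqref{controlled} with $\X$ as a continuous parameter, gives the stated continuity and differentiability. By Duhamel's formula,
\begin{equation}\label{malliavin}
J=D\Psi_1(w_1)J_{1,0}D\pi(x),\qquad
\cA h=D\Psi_1(w_1)\sum_i\int_0^1J_{1,t}\Psi_t^*F_i(w_t)\,\dot h^i_t\,dt.
\end{equation}
By the Aubin--Lions lemma, a bounded sequence in $\bE$ has a subsequence that converges in $H^k$ at some time $s<1$. For solutions of the linearised equation, we apply $J_{1,s}$ and conclude that $J$ is compact. For solutions of \eqref{transformed} with convergent drivers, we use continuity of the solution map from time $s$ and obtain the last assertion.
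\end{proof}

The next lemma follows the scheme of \cite{MP06,HP13,GH19}, in a purely qualitative form.

\begin{lemma}\label{lem:brackets}
Under Assumption~\ref{ass:P}, let $x\in\cY$ and $\X\in\sR_*$. Then the closure of $\cA\sD$ contains $G(u_1)$ for every $G\in\mathfrak L$.
\end{lemma}

\begin{proof}
Let $\ell\in(H^k)^*$ vanish on $\cA\sD$. For a vector field $G$ and $t\in(0,1]$, put
\[
\ell_t=\ell\circ D\Psi_1(w_1)J_{1,t},\qquad m_G(t)=\ell_t\big(\Psi_t^*G(w_t)\big).
\]
Then $m_G(1)=\ell(G(u_1))$. By the Hahn--Banach theorem it suffices to show that $m_G\equiv0$ for $G\in\mathfrak L$.

If $\zeta\in C^1((0,1];H^j)$ for all $j$, Duhamel's formula reads
\[
\zeta_1=J_{1,t}\zeta_t+\int_t^1J_{1,s}(\dot\zeta_s-L_s\zeta_s)\,ds.
\]
The $J_{1,t}$ are uniformly bounded, so by density they are strongly continuous on $(0,1]$. It follows that each $m_G$ is continuous, and that $\frac{d}{dt}\ell_t(\zeta_t)=\ell_t(\dot\zeta_t-L_t\zeta_t)$. Fix $t\in(0,1)$ and take $\zeta_r=\Psi_t^*G(w_r)$. Since pull-back preserves brackets, we get
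\begin{equation}\label{driftexp}
\ell_{t+s}\big(\Psi_t^*G(w_{t+s})\big)=m_G(t)+s\,m_{[F_0,G]}(t)+o(s).
\end{equation}

For a word $I=(i_1,\dots,i_p)$ in $\{1,\dots,d\}$, put $G_I=[F_{i_1},[\dots,[F_{i_p},G]\dots]]$, and let $\X^I$ be the corresponding iterated integral. The chain rule for geometric rough paths gives $d\Psi_t^*G=\sum_i\Psi_t^*[F_i,G]\,d\X^i$. With $N=\lfloor1/\gamma\rfloor$, the associated Euler expansion is
\begin{equation}\label{euler}
\Psi_{t+s}^*G(v)=\Psi_t^*G(v)+\sum_{1\le|I|\le N}\X^I_{t,t+s}\,\Psi_t^*G_I(v)+O(s^{(N+1)\gamma})
\end{equation}
in $H^k$, uniformly for $v$ in compact subsets of $H^\infty$. To see this, apply the usual expansion to the smooth function $(p,M)\mapsto MG(p)$ of the pair $(\Psi_t(v),D\Psi_t(v)^{-1})$, which solves a rough differential equation in a Sobolev space of high order. In the additive case (b), \eqref{euler} is Taylor's formula, with $\X^I=X^{i_1}\cdots X^{i_p}/p!$.

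Put $v=w_{t+s}$ in \eqref{euler}, apply $\ell_{t+s}$, and use \eqref{driftexp} for $G$ and for each $G_I$. Since $(N+1)\gamma>1$,
\begin{equation}\label{expansion}
m_G(t+s)-m_G(t)=\sum_{1\le|I|\le N}\X^I_{t,t+s}\,m_{G_I}(t)+s\,m_{[F_0,G]}(t)+o(s).
\end{equation}
Suppose that $m_G\equiv0$. Then $\sum_iX^i_{t,t+s}m_{[F_i,G]}(t)=O(s^{2\gamma})$ at every $t\in(0,1)$. Lemma~\ref{lem:noise}(ii) and continuity give $m_{[F_i,G]}\equiv0$ for $1\le i\le d$. Iterating, all $m_{G_I}$ vanish, and then \eqref{expansion} gives $m_{[F_0,G]}\equiv0$. Finally $m_{F_i}\equiv0$ for $i\ge1$ by \eqref{malliavin}. Hence $m_G\equiv0$ for all $G\in\mathfrak L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hormander}]
Since $S=\pi\circ S$, the range of $J$ lies in $T_{u_1}\cY$, and $u_1\in H^\infty$ by \ref{P3}. So \ref{A3} follows from \eqref{H} and Lemma~\ref{lem:brackets}, and Theorem~\ref{thm:main} applies.

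It remains to pass to continuous time. Start the equation from $\Pi$ and let $s>0$. The state $u_s$ is a function of $u_0$ and of the noise up to time $s$, and $\PP$ is invariant under real shifts. Therefore the joint law of $u_s$ and the noise shifted by $s$ is again a stationary state, and it equals $\Pi$. Thus $\Pi$ defines a stationary solution. Conversely, every stationary solution defines a stationary state.

By Lemma~\ref{lem:smooth}, $(u_{n+s})_{s\in[0,1]}\in C([0,1];\cY)$ is a continuous function of $(u_n,\X_n)$. By Theorem~\ref{thm:main}(i) it converges in law to the stationary solution on $[0,1]$, which gives $\E f(u_t)\to\int f\,d\mu$. Part (ii), applied to $\int_0^1f(u_s)\,ds$, gives the convergence of time averages.
\end{proof}

\section{Stochastic examples}\label{s:examples}

\subsection{The stochastic Landau--Lifshitz--Gilbert equation}
We impose Neumann conditions on $(0,1)$ by working with even functions on $\T=\R/2\Z$, equipped with normalised measure. Let
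\[
\cY=\{u\in H^1(\T;\R^3):u\text{ is even and }|u|=1\}.
\]
In \eqref{LLG}, let $\beta\in\R$ and let $g\colon\R^3\to\R^3$ be a polynomial map; this covers the usual anisotropy and applied fields. The profiles $\phi_i\colon\T\to\R^3$ are smooth and even. Let $\mathfrak g$ be the Lie algebra they generate under the pointwise vector product.

\begin{theorem}\label{thm:LLG}
Let $H\in(1/4,1)$, and suppose that $\mathfrak g$ is dense in the space of even functions in $H^1(\T;\R^3)$. Then \eqref{LLG} is globally well posed in $\cY$ and uniquely ergodic, and $\mu$ has full support. In particular, for each initial state and each non-empty open $O\subset\cY$, almost surely
\[
\liminf_{t\to\infty}\frac1t\int_0^t\mathbf 1_O(u_s)\,ds\ge\mu(O)>0.
\]
\end{theorem}

\begin{example}
Let $\phi>0$ be smooth and even with $\phi'\ne0$ on $(0,1)$, for instance $\phi=2+\cos\pi x$. Take $\phi_1=\phi\,\mathbf e_1$ and $\phi_2=\phi\,\mathbf e_2$. Then $\mathfrak g$ contains $\phi^{2j+1}\mathbf e_1$, $\phi^{2j+1}\mathbf e_2$ and $\phi^{2j+2}\mathbf e_3$ for all $j\ge0$. Polynomials in $\phi^2$ approximate in $C^1$ every smooth even function that is constant near $0$ and $1$, and such functions are dense among even functions in $H^1$. So two driving processes suffice, and the theorem covers the three-component noise $\phi(x)\,u\times d\X$ used in \cite{HN22}. Some condition on the profiles is needed: if $g=0$ and all $\phi_i$ are parallel to $\mathbf e_3$, then $\pm\mathbf e_3$ are two stationary solutions.
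\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:LLG}]
Take $k=1$, and let $\pi(y)$ be the even part of $y$ divided by its pointwise length. Write $\hat\varphi v=\varphi\times v$. Then $\Psi_t(w)=R_tw$, where $R_t(x)\in SO(3)$ solves $dR=\sum_i\hat\phi_iR\,d\X^i$ with $R_0=I$. A transformation of this kind was used in \cite{GLT16}. Assumption~\ref{ass:P} is verified in Appendix~\ref{app}. We check the other hypotheses of Theorem~\ref{thm:hormander}.

\emph{H\"ormander's condition.} The bracket of $u\mapsto\varphi\times u$ and $u\mapsto\varphi'\times u$ is $u\mapsto(\varphi'\times\varphi)\times u$. So $\mathfrak L$ contains $u\mapsto\varphi\times u$ for all $\varphi\in\mathfrak g$. Each $z\in T_u\cY$ equals $(u\times z)\times u$, and $u\times z$ is an even function in $H^1$. This gives \eqref{H}.

\emph{Dissipativity.} Fix a small $\eps_0>0$. Divide $[0,1]$ into $K$ equal intervals such that $\|R_tR_s^{-1}-I\|_{C^2}\le\eps_0$ whenever $s,t$ lie in the same interval. By the local estimate for linear rough equations, $K$ can be chosen polynomially bounded in the norm of $\X$. So $K$ has moments of all orders.

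Restart the transformation at the left end $s$ of each interval, and write $\|\cdot\|$ for the $L^2$ norm. For small $\eps_0$, \eqref{energy} and \eqref{poincare} below give
\[
\frac d{dt}\|w_x\|^2+\frac12\|w\times w_{xx}\|^2\le C,\qquad\text{hence}\qquad
\|\partial_xu_t\|\le e^{-(t-s)/4}\|\partial_xu_s\|+C.
\]
Iterating over the $K$ intervals yields
\[
\|\partial_xu_1\|\le e^{-1/4}\|\partial_xu_0\|+CK.
\]
On each interval we also get $\|w\|_\bE\le C(K+\|\partial_xu_0\|)^2$, by \eqref{poincare}. Apply \eqref{difference} on each interval and multiply the $K$ estimates. For some $p\ge1$, the Lipschitz constant of $S(\cdot,\X)$ within distance one of $u_0$ is then at most $\exp(C(K+\|\partial_xu_0\|)^p)$. Thus the inequalities in \ref{A2} hold with $V(u)=C_1\|u_x\|^p$ and $\Gamma=C_2K^p$, for suitable $C_1,C_2$. The compactness in \ref{A2} follows from Lemmas~\ref{lem:smooth} and~\ref{lem:existence}.

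\emph{Reachability.} Fix $u_0$ and $\X$, and let $M$ be a finite product of matrices $\exp(t\hat\phi_i)$. Using successive bumps, choose $h\in\sD$ such that the solution of $\dot M_t=\sum_i\dot h^i_t\hat\phi_iM_t$, $M_0=I$, ends at $M$. Let $h^\eps$ be $h$ compressed into $[1-\eps,1]$. The rotation associated with $T_{h^\eps}\X$ is $R^\eps=RG^\eps$, where
\[
\dot G^\eps=\sum\nolimits_i\dot h^{\eps,i}\,R^{-1}\hat\phi_iR\,G^\eps,\qquad G_0^\eps=I.
\]
So $R^\eps=R$ on $[0,1-\eps]$, and $R^\eps$ is bounded in $C^2$ uniformly in $t$ and $\eps$. Rescaling time on $[1-\eps,1]$ shows that $R_1^\eps\to MR_1$. By Lemma~\ref{lem:existence} and \eqref{difference}, the transformed solutions satisfy $w^\eps_1\to w_1$. Hence $S(u_0,T_{h^\eps}\X)\to MS(u_0,\X)$ in $H^1$.

The Trotter and commutator formulas hold in the Banach algebra $H^1(\T;\R^{3\times3})$. By density of $\mathfrak g$, the closure of the group of all such $M$ therefore contains $e^{\hat\varphi}$ for every even $\varphi\in H^1$. If $u,v\in\cY$ are close and $\vartheta$ is their pointwise angle, then $v=e^{\hat\varphi}u$ with $\varphi=\frac{\vartheta}{\sin\vartheta}\,u\times v$. So the closed group has open orbits in $\cY$. As $\cY$ is connected, it acts transitively. Thus \ref{A4} holds with $N=1$ for every $x_*\in\cY$, which also gives full support.
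\end{proof}

\subsection{The two-dimensional Navier--Stokes equations}
Let $\cY$ be the space of mean-zero functions in $L^2((\R/2\pi\Z)^2)$, and let $\mathcal K$ be the Biot--Savart operator. Put $b(\xi,\zeta)=\mathcal K\xi\cdot\nabla\zeta$ and $\tilde b(\xi,\zeta)=b(\xi,\zeta)+b(\zeta,\xi)$. For smooth $e_1,\dots,e_d\in\cY$, consider the vorticity equation
\begin{equation}\label{NS}
d\xi=(\nu\Delta\xi-b(\xi,\xi))\,dt+\sum_{i=1}^de_i\,dB^i.
\end{equation}

\begin{theorem}\label{thm:NS}
Suppose that the smallest linear space containing the $e_i$ and stable under all maps $\tilde b(e_i,\cdot)$ is dense in $\cY$. Then \eqref{NS} is uniquely ergodic for every $\nu>0$ and every $H\in(0,1)$.
\end{theorem}

The hypothesis is the one in \cite{HM06,MP06}. It is shown there to hold, for instance, for the four functions $\sin x_1$, $\cos x_1$, $\sin(x_1+x_2)$, $\cos(x_1+x_2)$.

\begin{proof}
We use the drivers (b), with $k=0$ and $\Psi_t(w)=w+\sum_ie_iX^i_t$, and we let $\pi$ remove the mean. The Sobolev inequalities give
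\[
\|b(\xi,\zeta)\|_{H^{-1}}\le C\min\big(\|\xi\|_{H^1}\|\zeta\|,\ \|\xi\|\,\|\zeta\|_{H^1}\big).
\]
This implies \ref{P1} and, by the energy estimate, \ref{P2}. Property \ref{P3} is classical. For a constant vector field $\zeta$ we have $[e_i,[F_0,\zeta]]=\tilde b(e_i,\zeta)$, so \eqref{H} holds.

Let $K$ be the least number of equal subintervals of $[0,1]$ on each of which $X$ oscillates by at most $\eps_0$. It is locally bounded on $\sR$ and has moments of all orders. On one such interval, with left end $s$, put $\eta=\sum_ie_iX^i_{s,t}$ and $w=\xi-\eta$. Then
\[
\frac12\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2=\langle\nu\Delta\eta-b(w+\eta,\eta),w\rangle\le C\eps_0(\|w\|+\|w\|^2).
\]
For small $\eps_0$ this gives $\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2\le C$. Iterating,
\[
\|\xi_1\|\le e^{-\nu/2}\|\xi_0\|+CK,\qquad\int_0^1\|\xi\|_{H^1}^2\,dt\le C(K+\|\xi_0\|)^3.
\]
The difference $z$ of $\xi$ and another solution $\bar\xi$ satisfies $\dot z=\nu\Delta z-b(\bar\xi,z)-b(z,\xi)$. Hence $\|z_1\|\le\exp(C\int_0^1\|\xi\|_{H^1}^2dt)\|z_0\|$. So \ref{A2} holds with $V=C_1\|\xi\|^3$ and $\Gamma=C_2K^3$, the compactness coming from Lemma~\ref{lem:smooth}.

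With zero driver, $\|\xi_N\|\le e^{-\nu N}\|\xi_0\|$. Since $\sD$ is dense in $\sR$ and $S$ is continuous, \ref{A4} holds with $x_*=0$. Theorem~\ref{thm:hormander} applies.
\end{proof}

\appendix
\section{Some technical results}\label{app}

We verify Assumption~\ref{ass:P} for \eqref{LLG}. Let $R$ be continuous in time with values in the even functions of $C^2(\T;SO(3))$. Put $A=R^TR_x$, which is antisymmetric, and $\nabla_A=\partial_x+A$. Equation \eqref{transformed} becomes
\begin{equation}\label{gauge}
\begin{aligned}
\dot w&=\nabla_A^2w+|\nabla_Aw|^2w+\beta\,w\times\nabla_A^2w+w\times R^Tg(Rw)\\
&=w_{xx}+\beta\,w\times w_{xx}+|w_x|^2w+P,
\end{aligned}
\end{equation}
where $P$ is a polynomial in $(w,w_x,R,R_x,R_{xx})$ that is affine in $w_x$. For $w\in\bE$ we have $w\in L^\infty_tL^\infty_x$ and $w_x\in L^2_tL^\infty_x\cap L^\infty_tL^2_x$. So the right side is a continuous polynomial map into $\bF$, and \ref{P1} holds.

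\begin{lemma}\label{lem:linear}
Property \ref{P2} holds. Moreover, let $w,\bar w\in\bE$ solve \eqref{gauge} with $R,\bar R$ on an interval $[s,s']\subset[0,1]$. Let $\Lambda\ge2$ bound their $\bE$-norms and the $C^2$-norms of $R_t$ and $\bar R_t$. Then
\begin{equation}\label{difference}
\|w-\bar w\|_\bE\le e^{C\Lambda^c}\big(\|w_s-\bar w_s\|_{H^1}+\|R-\bar R\|_{L^2(s,s';C^2)}\big).
\end{equation}
\end{lemma}

\begin{proof}
Both the linearised equation and the equation for $z=w-\bar w$ have the form
\[
\dot z=z_{xx}+\beta\,w\times z_{xx}+b_1z_x+b_0z+f,\qquad
\int\big(\|b_1\|_{L^\infty}^2+\|b_0\|^2\big)dt\le C\Lambda^c.
\]
Here we used $|b_1|\le C\Lambda^c(1+|w_x|+|\bar w_x|)$ and $|b_0|\le C\Lambda^c(1+|w_{xx}|+|\bar w_{xx}|+|w_x|^2+|\bar w_x|^2)$. For the difference, $\|f_t\|\le C\Lambda^c\|R_t-\bar R_t\|_{C^2}$. Test with $z-z_{xx}$. Since $(w\times z_{xx})\cdot z_{xx}=0$ and $\|b_0z\|\le C\|b_0\|\,\|z\|_{H^1}$,
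\[
\frac d{dt}\|z\|_{H^1}^2+\|z_{xx}\|^2\le C\big(\Lambda^2+\|b_1\|_{L^\infty}^2+\|b_0\|^2\big)\|z\|_{H^1}^2+C\|f\|^2.
\]
Gronwall's lemma and the equation give $\|z\|_\bE\le e^{C\Lambda^c}(\|z_s\|_{H^1}+\|f\|_\bF)$. This bound is uniform when $\beta$, $b_0$, $b_1$ are multiplied by $\lambda\in[0,1]$. Solvability follows by the method of continuity from the heat equation.
\end{proof}

\begin{lemma}\label{lem:existence}
For $w_0\in\cY$, equation \eqref{gauge} has a unique solution in $\bE$. It takes values in $\cY$, and $\|w\|_\bE$ is bounded in terms of $\|w_0\|_{H^1}$ and $\sup_t\|R_t\|_{C^2}$. With $\tau=w\times w_{xx}$,
\begin{gather}
\frac d{dt}\|w_x\|^2+\|\tau\|^2\le C\|A\|_{L^\infty}^2\|w_x\|^2+C(1+\|A\|_{C^1})^4,\label{energy}\\
\|w_x\|_{L^\infty}\le\|\tau\|,\qquad\|w_{xx}\|^2\le(1+\|w_x\|^2)\|\tau\|^2.\label{poincare}
\end{gather}
If $R$ comes from a driver $\X$, then \ref{P3} holds.
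\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{difference}, and it implies that a solution is even. The function $\rho=|w|^2-1$ solves $\dot\rho=\rho_{xx}+2|\nabla_Aw|^2\rho$, with $|\nabla_Aw|^2\in L^1_tL^\infty_x$. Hence $|w|=1$.

Write $\nabla_A^2w=w_{xx}+Y$ with $Y=2Aw_x+(A_x+A^2)w$. Since $|w|=1$, \eqref{gauge} reads
\[
\dot w=w\times W,\qquad W=-\tau+\beta w_{xx}-w\times Y+\beta Y+R^Tg(Rw).
\]
Therefore $\frac12\frac d{dt}\|w_x\|^2=-\langle w_{xx},\dot w\rangle=\langle\tau,W\rangle$. As $\tau\cdot w_{xx}=0$, Young's inequality gives \eqref{energy}. Next, $\tau=\partial_x(w\times w_x)$ and $|w\times w_x|=|w_x|$, while $w_x(0)=0$ by evenness. This gives the first inequality in \eqref{poincare}. The second follows from $|w_{xx}|^2=|\tau|^2+|w_x|^4$. Together these estimates bound $\|w\|_\bE$.

For existence, replace the data by $(w_0(\lambda|x|),R_{\lambda t},\lambda g)$ with $\lambda\in[0,1]$ and $|x|\le1$. For $\lambda=0$ the solution is constant. The set of $\lambda$ for which a solution exists is open, by \ref{P2} and the implicit function theorem. It is closed by the a priori bound and \eqref{difference}, in which the change of $g$ is one more forcing term. So it contains $\lambda=1$.

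Finally, if $R$ comes from a driver, it is H\"older continuous in time with values in each $C^j$. The solution $w$ is continuous and $w_x\in L^6_{t,x}$. The $L^p$ theory for parabolic systems \cite[Chapter VII]{LSU68} gives $w\in W^{2,1}_3$ locally in $t>0$. Then $w_x$ lies locally in every $L^p$, so $w$ lies locally in every $W^{2,1}_p$, and $w_x$ is H\"older continuous. Schauder estimates and differentiation in $x$ now give $w\in C^1((0,1];H^j)$ for all $j$.
\end{proof}

\end{document}
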